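\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\usepackage[textwidth=15cm,textheight=22cm,hcentering]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{theo*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\M}{\mathrm{M}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\DM}{\mathbf{DM}}
\newcommand{\DMT}{\mathbf{DMT}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bM}{\overline{\mathcal{M}}}
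\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ord}{\on{ord}}
\newcommand{\ex}{\on{ex}}

\title{Mumford's conjecture for the stable Chow ring of the moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue for algebraic cycles of the theorem of Madsen and Weiss. The inverse limit of the rational Chow rings of the moduli spaces of curves with a tangent vector, taken along the maps that add a handle, is the polynomial ring on the $\kappa$ classes. A similar statement holds for all motivic cohomology groups.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Moduli spaces often come in families indexed by an integer, and their cohomology tends to a limit that is much simpler than the individual terms. This limit is known for configurations of points in the plane (Arnol'd, Segal), for rational functions (Segal), for abelian varieties (Borel) and for curves (Harer, Madsen--Weiss). All of these spaces are algebraic, so one can ask whether algebraic cycles see the same limit. Horel studied this question for configuration spaces in \cite{horel}. We study it for curves.

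Let $\cM_g^1$ be the moduli space of smooth projective complex curves of genus $g$ with a marked point and a nonzero tangent vector at that point. It is a smooth variety, and its complex points form a classifying space for the mapping class group of a surface of genus $g$ with one boundary circle. Mumford defined classes $\kappa_i$ in the Chow group $\CH^i(\cM_g^1)$ in \cite{mumford}. His conjecture about their images in cohomology is now a theorem.

\begin{theo*}[Harer \cite{harer}, Madsen--Weiss \cite{madsenweiss}]
The map
\[\Q[\kappa_1,\kappa_2,\ldots]\to \H^*(\cM_g^1(\C),\Q)\]
is an isomorphism in a range of degrees that tends to infinity with $g$.
\end{theo*}

To state a version for cycles we need maps between the Chow rings, which we always take with rational coefficients. Fix a curve $\varepsilon$ of genus one with two marked points and a nonzero tangent vector at each. Attaching $\varepsilon$ at its first point sends $\cM_g^1$ to a boundary divisor of $\bM_{g+1,1}$, and the tangent vectors trivialize the normal bundle of this divisor. A class on $\cM_{g+1}^1$ can therefore be extended over the divisor and then restricted to it without ambiguity. This gives a ring homomorphism
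\[\sigma^*:\CH^*(\cM_{g+1}^1)\to\CH^*(\cM_g^1),\]
the algebraic counterpart of adding a handle. Our main result is the following.

\begin{theo*}[\ref{coro: main}]
For any choice of $\varepsilon$, the map of graded rings
\[\Q[\kappa_1,\kappa_2,\ldots]\to\bigoplus_i\varprojlim_g\CH^i(\cM_g^1)\]
is an isomorphism. Moreover, for each $g$ there is an integer $k$ such that every class in the image of $\CH^*(\cM^1_{g+k})\to\CH^*(\cM_g^1)$ is a polynomial in the $\kappa_i$.
\end{theo*}

We deduce this from a statement about motives (Theorem \ref{theo: main}), which also computes the limit of all the higher Chow groups. In codimension one the result follows from Harer's computation of the Picard group \cite{harer2}. We know of no earlier determination of the limit in any higher codimension. The ring $\CH^*(\cM_g)$ is known to be generated by the $\kappa_i$ for $g\leq 9$, by work of Mumford, Faber, Izadi, Penev--Vakil and Canning--Larson (see \cite{canninglarson}). It is not so generated for $g=12$ or $g\geq 16$ \cite{vanzelm,arena}. The closest results in large genus are the computations of the stable Chow rings of Hurwitz spaces of degree at most five by Patel--Vakil \cite{patelvakil} and Canning--Larson \cite{hurwitz}. These positive results rest on unirational parametrizations, and $\cM_g$ has none when $g$ is large \cite{harrismumford}.

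The idea that we take from \cite{horel} is to map the spaces of interest to auxiliary spaces of polynomials, to prove by stratification that the motives of the latter are mixed Tate, and to use the conservativity of the Betti realization on mixed Tate motives to import a theorem from topology. We cannot expect the motive of $\cM_g^1$ to be mixed Tate. Instead we show that the stabilization \emph{maps} factor through mixed Tate motives, in any given range of weights. The steps are as follows.
\begin{itemize}
\item[-] Up to an affine bundle, $\cM_g^1$ is a space of singular plane curves $y^d=x^e+\cdots$ with a fixed $\delta$-invariant (Lemma \ref{lemm: Y}).
\item[-] Adding a term of very high degree in $x$ increases $e$ without changing $d$ or $\delta$. On moduli spaces, this amounts to attaching a fixed curve $\Gamma$ (Proposition \ref{prop: degeneration}).
\item[-] When $e$ is large compared to $d$ and $\delta$, the motive of this space of plane curves is mixed Tate in a large range of weights (Proposition \ref{prop: Y is Tate}).
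\item[-] A nilpotence argument replaces $\Gamma$ by a long chain of copies of $\varepsilon$ (Proposition \ref{prop: sigma is Tate}).
\item[-] Conservativity then reduces the theorem to its topological counterpart (Proposition \ref{prop: criterion}).
\end{itemize}
The affine bundle in the first step comes from Bianchi's proof of Mumford's conjecture \cite{bianchi,daspetersen}, which uses one function with a single pole where we use two. The stratification in the third step is in the style of Vakil--Wood \cite{vakilwood} and Farb--Wolfson \cite{farbwolfson}, and its local ingredient is the geometry of root valuation strata of Goresky, Kottwitz and MacPherson \cite{gkm}. The nilpotence in the fourth step is a variant of the theorem of Voevodsky and Voisin \cite{nilpotence,voisin}.

The theorem has a consequence for zero-cycles, whose classes on $\bM_{g,n}$ were studied by Pandharipande and Schmitt \cite{zerocycles}.

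\begin{theo*}[\ref{coro: compact}]
For each $g$ there is an integer $k$ such that all smooth pointed curves of genus $g$ have the same class in $\CH_0(\bM_{g+k,1})$ once a chain of $k$ copies of $\varepsilon$ is attached to them.
\end{theo*}

Our results concern the limit. We do not prove that $\sigma^*$ is an isomorphism in a fixed codimension for large $g$, which would be the analogue of Harer's stability theorem, and we give no bound for $k$.

\section{Mixed motives}

A variety is a reduced quasi-projective scheme over $\C$, not necessarily irreducible. We write $\DM$ for Voevodsky's triangulated category of geometric motives over $\C$ with rational coefficients \cite{voevodsky,mvw}. A variety $X$ has a motive $\M(X)$ and a motive with compact support $\M^c(X)$. For $X$ smooth we put
\[\H^p(X,\Q(q))=\DM(\M(X),\Q(q)[p]).\]
This group is $\CH^q(X)$ if $p=2q$, and it is zero if $q<0$. We use the following standard facts.
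\begin{itemize}
\item[(M1)] A closed subvariety $Z\subset X$ gives a distinguished triangle $\M^c(Z)\to\M^c(X)\to\M^c(X-Z)$. Both $\M$ and $\M^c$ send products to tensor products.
\item[(M2)] If $X'\to X$ is an affine bundle of rank $r$, then $\M(X')\cong\M(X)$ and $\M^c(X')\cong\M^c(X)(r)[2r]$.
\item[(M3)] If $X$ is smooth of pure dimension $n$, then $\M(X)\cong\M^c(X)^\vee(n)[2n]$.
\item[(M4)] If $X'\to X$ is finite and surjective, and its fibers are the orbits of a finite group acting on $X'$, then $\M(X)$ and $\M^c(X)$ are the invariant summands of $\M(X')$ and $\M^c(X')$. In particular, a finite bijection induces isomorphisms.
\end{itemize}

For $X$ smooth, we put $\H_0(X)=\DM(\Q(0),\M(X))$. This is the zeroth Suslin homology group. It is spanned by the classes of points, and the map to a point gives a degree homomorphism $\H_0(X)\to\Q$.

\begin{lemm}\label{lemm: nilpotence}
Let $X$ be smooth and connected, and let $\beta\in\H_0(X)$ have degree zero. Then $\beta^{\otimes n}:\Q(0)\to\M(X)^{\otimes n}$ is zero for $n$ large.
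\end{lemm}

\begin{proof}
Finitely many points of $X$ lie in the image of a smooth connected affine curve, so we may assume that $X=\overline X-D$ is such a curve. A base point gives a splitting $\M(X)=\Q(0)\oplus N$, and $\beta$ factors through $N$. Being symmetric, $\beta^{\otimes n}$ factors through $\on{Sym}^nN$. By (M4), this motive is the cone of the map $\M(\on{Sym}^{n-1}X)\to\M(\on{Sym}^nX)$ which adds the base point. For $n$ large, Riemann--Roch shows that both symmetric powers are affine bundles over the generalized Jacobian of $(\overline X,D)$, compatibly with this map. Hence $\on{Sym}^nN=0$.
\end{proof}

\subsection*{Specialization}

For a smooth morphism $t:X\to\A^r$, we write $X_0=t^{-1}(0)$ and $X^*=t^{-1}(\Gm^r)$. The next proposition is the motivic form of Deligne's tangential base points \cite{deligne}. We only need $r=1$ and $r=2$.

\begin{prop}\label{prop: sp}
There are morphisms $\spe_t:\M(X_0)\to\M(X^*)$ with the following properties.
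\begin{enumerate}
\item The composite $\M(X_0)\to\M(X^*)\to\M(X)$ is induced by the inclusion of $X_0$.
\item They are natural for morphisms $X'\to X$ lying over a map $\A^{r'}\to\A^r$ whose coordinates are nonconstant monomials.
\item If $t=(t_1,t_2)$, then $\spe_t=\spe_{t_2}\circ\spe_{t_1}$, where $\spe_{t_1}$ is formed on $\{t_2=0\}$ and $\spe_{t_2}$ on $\{t_1\neq0\}$. The same holds with the indices exchanged.
\item For $W$ smooth, the morphism attached to $W\times X$ is $\id\otimes\spe_t$. The morphism attached to the identity of $\A^r$ is the class of the point $1\in\Gm^r$.
\item If $r=1$ and $\zeta$ is a root of unity, then $\spe_{\zeta t}=\spe_t$.
\item Suppose that $r=1$, that $\Gm$ acts on a smooth variety $W$, and that $f:X^*\to W$ is a morphism. Then $\M(t^a\cdot f)\circ\spe_t=\M(f)\circ\spe_t$ for every integer $a$.
\end{enumerate}
\end{prop}

\begin{proof}
We use motives over a base and the six operations \cite{ayoub,cd}. Let $N\in\DM$, and write $N_S$ for its pullback to a variety $S$. For $S$ smooth we have $\DM(\M(S),N)=\on{Hom}(\Q_S,N_S)$. Let $L$ be the direct image of $N_{\Gm^r}$ to the point, and let $i:X_0\to X$ and $j:X^*\to X$ be the inclusions. The map $t$ induces $L_X\to j_*N_{X^*}$.

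We claim that $L_{X_0}\to i^*j_*N_{X^*}$ is an isomorphism. Smooth base change reduces this to $X=\A^r$, and the K\"unneth formula reduces it to $r=1$. The fiber of the map is then $p_*j_!N_{\Gm}$, where $p$ is the projection of $\A^1$ to the point. This is also the fiber of $p_*N_{\A^1}\to N$, so it vanishes by homotopy invariance.

There is thus a unique morphism $a_t:i^*j_*N_{X^*}\to N_{X_0}$ whose restriction to $L_{X_0}$ is evaluation at $1\in\Gm^r$. The composite
\[\on{Hom}(\Q_X,j_*N_{X^*})\to\on{Hom}(\Q_{X_0},i^*j_*N_{X^*})\xrightarrow{a_t}\on{Hom}(\Q_{X_0},N_{X_0})\]
is natural in $N$, and it defines $\spe_t$ by the Yoneda lemma.

Property (1) holds because $N\to L\to N$ is the identity. In (2) and (3), both sides are induced by morphisms out of $i^*j_*N_{X^*}$, or out of its pullback to $X_0'$, so they can be compared on $L$. There they are both evaluation at $1$, since a monomial map sends $1$ to $1$. The first part of (4) follows on replacing $N$ by $\M(W)^\vee\otimes N$, and the second part is the definition. Property (5) holds because $\zeta$ and $1$ have the same class in $\H_0(\Gm)=\Q\oplus(\C^\times\otimes\Q)$. Finally, apply (2) to the graph $X\to X\times\A^1$ of $t$. By (3) and (4), the composite of $\spe_t$ with $(\id,t):X^*\to X^*\times\Gm$ is $\spe_t\otimes[1]$. This gives (6).
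\end{proof}

\section{Mixed Tate motives}

Fix an integer $c\geq1$. Let $\DM^{\geq c}$ be the thick subcategory of $\DM$ generated by the motives $\M(X)(c)$ with $X$ smooth, and let $\DM_{<c}$ be the Verdier quotient $\DM/\DM^{\geq c}$. For a set $I$ of integers, let $\DMT_I$ be the thick subcategory of $\DM$ generated by the $\Q(i)$ with $i\in I$. The objects of $\DMT_{\mathbf Z}$ are the mixed Tate motives.

Motivic cohomology vanishes in negative weights, so there are no nonzero maps from $\DM^{\geq c}$ to $\DMT_{(-\infty,c)}$. Consequently, maps into an object of $\DMT_{(-\infty,c)}$ are the same in $\DM$ and in $\DM_{<c}$. In particular, this category embeds in $\DM_{<c}$ as a thick subcategory.

\begin{defi}
A motive is \textbf{Tate below $c$} if it becomes isomorphic in $\DM_{<c}$ to an object of $\DMT_{(-\infty,c)}$. A morphism of motives is \textbf{$c$-Tate} if its image in $\DM_{<c}$ factors through an object of $\DMT_{[0,c)}$.
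\end{defi}

The motives that are Tate below $c$ form a thick subcategory, which contains $\DM^{\geq c}$ and all mixed Tate motives. The $c$-Tate morphisms are stable under sums and under composition with arbitrary morphisms on either side.

The Betti cohomology $\H_B^*(N)$ of a motive carries a functorial mixed Hodge structure, which is Deligne's for the motive of a smooth variety \cite{huber}. Objects of $\DM^{\geq c}$ have weights at least $2c$, and $\H_B^*(\Q(i))$ has weight $2i$. Since morphisms of mixed Hodge structures are strict,
\[\H_{<c}(N)=W_{2c-1}\H_B^*(N)\]
is a cohomological functor on $\DM_{<c}$. It agrees with $\H_B^*$ on $\DMT_{(-\infty,c)}$.

A mixed Tate motive $T$ has a finite functorial filtration by objects $T^{\geq i}\in\DMT_{[i,\infty)}$, whose graded piece $\gr_iT$ is a finite sum of shifts of $\Q(i)$ \cite[Section 1]{levine}. The connecting maps in Betti cohomology vanish for weight reasons, so there is a natural isomorphism
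\begin{equation}\label{eq: gr}
\H_B^*(\gr_iT)\cong\gr^W_{2i}\H_B^*(T).
\end{equation}
The cohomology of a variety has nonnegative weights. Hence, if $X$ is smooth and $\M(X)$ is Tate below $c$, then $\M(X)$ is isomorphic in $\DM_{<c}$ to an object of $\DMT_{[0,c)}$.

Here is the form of conservativity that we need.

\begin{lemm}\label{lemm: conservativity}
In $\DMT_{[0,c)}$, a composite of $c$ morphisms that are zero in Betti cohomology is zero.
\end{lemm}

\begin{proof}
Let $f:T\to T'$ be zero in Betti cohomology. The functor $\H_B^*$ is faithful on sums of shifts of $\Q(i)$, so $\gr_if=0$ by \eqref{eq: gr}. Therefore $T^{\geq i}\to T'^{\geq i}$ factors through $T'^{\geq i+1}$. The lemma follows, because $T^{\geq0}=T$ and $T^{\geq c}=0$ for every object $T$ of $\DMT_{[0,c)}$.
\end{proof}

\begin{prop}\label{prop: criterion}
Let $A_1\xrightarrow{\sigma}A_2\xrightarrow{\sigma}\cdots$ be a sequence of motives, with compatible morphisms $\kappa:A_g\to K$ to an object $K$ of $\DMT_{[0,c)}$. Assume that
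\begin{enumerate}
\item the map $\H_{<c}(K)\to\H_{<c}(A_g)$ is an isomorphism for $g$ large;
\item for each $g$, some iterate $\sigma^k:A_g\to A_{g+k}$ is $c$-Tate.
\end{enumerate}
Then for each $g$ there are an integer $k$ and a morphism $\psi:K\to A_{g+k}$ in $\DM_{<c}$ such that $\psi\kappa=\sigma^k$ and $\kappa\psi=\id$.
\end{prop}

\begin{proof}
We work in $\DM_{<c}$, and we may assume that (1) holds from $g$ on. By (2), we can factor successive iterates of $\sigma$ as
\[A_g=A_{g_1}\to T_1\to A_{g_2}\to T_2\to\cdots\]
with each $T_j$ in $\DMT_{[0,c)}$. Taking the fibers of the maps to $K$ gives a compatible sequence
\[A'_{1}\to T'_1\to A'_{2}\to T'_2\to\cdots\]
in which $T'_j\in\DMT_{[0,c)}$ and $\H_{<c}(A'_j)=0$. The maps $T'_j\to T'_{j+1}$ are then zero in Betti cohomology, so $T'_1\to T'_{c+1}$ is zero by Lemma \ref{lemm: conservativity}. It follows that $A'_1\to A_g\to A_{g_{c+2}}$ is zero. Thus $\sigma^k=\psi\kappa$ for some $\psi$, where $k=g_{c+2}-g$.

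Now $(\kappa\psi-\id)\kappa=0$, so $\kappa\psi-\id$ is zero in Betti cohomology by (1), hence nilpotent. Therefore $\kappa\psi$ is invertible and $(\kappa\psi)^{-1}\kappa=\kappa$. The morphism $\psi(\kappa\psi)^{-1}$ has both required properties.
\end{proof}

\section{Moduli spaces of curves and the gluing maps}

A \textbf{framed point} on a curve is a smooth point together with a nonzero tangent vector. For $n\geq1$ and $2g-2+n>0$, let $\cM_g^n$ be the moduli space of smooth connected projective curves of genus $g$ with $n$ distinct ordered framed points. It is a $\Gm^n$-torsor over $\cM_{g,n}$. An automorphism of finite order that fixes a framed point is trivial, so $\cM_g^n$ is a smooth connected variety. We write $A_g=\M(\cM_g^1)$ for $g\geq1$.

We now construct gluing maps between the motives of these varieties. The construction is familiar from logarithmic geometry (compare \cite{dpp}). The facts that we use about the boundary of $\bM_{g,n}$ can be found in \cite{acg}.

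Let $\tau$ be a stable tree of total genus $g$, with $n\geq1$ legs and $r\in\{1,2\}$ edges. Cutting an edge divides the genus and the set of legs in two. If $r=2$, we assume that the two edges give different divisions. Let $\bM_\tau\subset\bM_{g,n}$ be the open substack of curves whose dual graph is a contraction of $\tau$. Each edge defines a smooth divisor $D_i\subset\bM_\tau$. These divisors meet transversally in the product $\prod_v\cM_{g_v,n_v}$ over the vertices of $\tau$. The normal bundle of $D_i$ is the tensor product of the tangent lines to the two branches at the node. We normalize this identification so that, for a family with local equation $uv=t$, the vector $\partial_t$ corresponds to $\partial_u\otimes\partial_v$.

Let $X_\tau$ be the torsor over $\bM_\tau$ that parametrizes framings of the $n$ marked points and trivializations of the line bundles $\cO(D_i)$. An automorphism preserving these data is trivial on a component with a leg, and then on each neighbouring component in turn. Hence $X_\tau$ is a smooth variety. The canonical sections of the $\cO(D_i)$ define a smooth morphism $t:X_\tau\to\A^r$. Taking tensor products of tangent vectors at the nodes gives a morphism $\prod_v\cM_{g_v}^{n_v}\to X_{\tau,0}$.

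\begin{defi}
The \textbf{gluing map} of $\tau$ is the composite
\[\bigotimes_v\M(\cM_{g_v}^{n_v})\to\M(X_{\tau,0})\xrightarrow{\spe_t}\M(X_\tau^*)\to\M(\cM_g^n).\]
\end{defi}

\begin{lemm}\label{lemm: associativity}
If $\tau$ has two edges, its gluing map is obtained by gluing first along one edge and then along the other, in either order.
\end{lemm}

\begin{proof}
Let $\tau_1$ be the subtree containing the first edge, let $v$ be the remaining vertex, and let $\tau_2$ be obtained from $\tau$ by contracting the first edge. Attaching curves along the second edge defines a morphism $X_{\tau_1}\times\cM_{g_v}^{n_v}\to\{t_2=0\}$ compatible with $t_1$. Forgetting the trivialization of $\cO(D_1)$ defines a morphism $\{t_1\neq0\}\to X_{\tau_2}$ compatible with $t_2$. We conclude by parts (2), (3) and (4) of Proposition \ref{prop: sp}.
\end{proof}

A gluing map can be computed from any family that opens the node.

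\begin{lemm}\label{lemm: recognition}
Let $\tau$ have one edge and let $t:X\to\A^1$ be smooth. Consider a family of stable curves with $n$ framed points over $X$, which is smooth over $X^*$. Assume that over $X_0$ it is obtained by attaching, according to $\tau$, two families of smooth curves with framed points. Assume also that at each node the family has the formal equation $uv=t$, where $\partial_u$ and $\partial_v$ are the given tangent vectors. Then the two composites
\[\M(X_0)\xrightarrow{\spe_t}\M(X^*)\to\M(\cM_g^n),\qquad \M(X_0)\to\bigotimes_v\M(\cM_{g_v}^{n_v})\to\M(\cM_g^n)\]
are equal.
\end{lemm}

\begin{proof}
The classifying map $X\to\bM_\tau$ pulls the boundary divisor back to $X_0$. It therefore lifts to a morphism $X\to X_\tau$ over $\A^1$. The hypothesis on $u$ and $v$ says that on $X_0$ this lift is the composite $X_0\to\prod_v\cM_{g_v}^{n_v}\to X_{\tau,0}$. Now apply Proposition \ref{prop: sp}(2).
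\end{proof}

Let $h\geq1$ and $\alpha\in\H_0(\cM_h^2)$. Gluing at the first point of $\alpha$ defines operators
\[[\alpha]:A_g\to A_{g+h}.\]
Gluing the second point of $\alpha$ to the first point of $\alpha'\in\H_0(\cM_{h'}^2)$ defines a class $\alpha'\alpha\in\H_0(\cM_{h+h'}^2)$, whose degree is the product of the degrees. By Lemma \ref{lemm: associativity}, we have $[\alpha'\alpha]=[\alpha'][\alpha]$. A composite $[\alpha_k]\cdots[\alpha_1]$ factors through $\id\otimes\alpha_1\otimes\cdots\otimes\alpha_k$. Lemma \ref{lemm: nilpotence} thus has the following consequence.

\begin{coro}\label{coro: nilpotent operators}
If $\beta\in\H_0(\cM_h^2)$ has degree zero, there is an integer $n$ such that every composite of operators $[\alpha_i]$ in which $[\beta]$ occurs at least $n$ times is zero.
\end{coro}

For the rest of the paper we fix a point $\varepsilon\in\cM_1^2$ and put $\sigma=[\varepsilon]$. By Proposition \ref{prop: sp}(1), it induces on Chow groups the map $\sigma^*$ of the introduction.

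The classes $\kappa_i$, $i\geq1$, extend to the spaces $\bM_{g,n}$ in such a way that their restriction to a boundary divisor is the sum of the classes $\kappa_i$ of the two factors \cite{ac}. On $\cM_g^1$ these extensions agree with Mumford's classes, because the cotangent line at the marked point is trivial. Applying Proposition \ref{prop: sp}(1) once more, we see that $\sigma^*$ preserves every monomial in the $\kappa_i$. We give $\kappa_i$ degree $i$, and we let $K_c$ be the sum of one copy of $\Q(q)[2q]$ for each monomial of degree $q<c$. The monomials define morphisms
\[\kappa:A_g\to K_c\qquad\text{with}\qquad\kappa\sigma=\kappa.\]

\section{Plane models and their degenerations}

Let $d,e\geq2$ be coprime integers. We denote by $\cP^{d,e}$ the affine space of polynomials
\[F=y^d-x^e+\sum_{di+ej<de}a_{ij}x^iy^j.\]
Its dimension is $(d+1)(e+1)/2-1$. The discriminant of $F$ with respect to $y$ is a fixed nonzero constant times a monic polynomial $\Delta_F(x)$ of degree $(d-1)e$.

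Let $Y_g^{d,e}$ be the scheme over $\cM_g^1$ that parametrizes a curve $C$ with a framed point $p$, together with two regular functions $x,y$ on $C-p$ whose expansions at $p$ begin with $u^{-d}$ and $u^{-e}$. Here $u$ is any local parameter such that $\partial_u$ is the given tangent vector. We put
\[\delta=\frac{(d-1)(e-1)}2-g.\]

At a point of $Y_g^{d,e}$, the characteristic polynomial of $y$ over $\C[x]$ is an element $F$ of $\cP^{d,e}$. Conversely, let $F\in\cP^{d,e}$ and set $x=u^{-d}$. By Hensel's lemma, $F$ has a unique root $y=u^{-e}(1+\cdots)$ in $\C((u))$, and the $d$ conjugates of this root are distinct because $e$ is prime to $d$. So $F$ is irreducible, its normalization has a single point at infinity, and $u$ determines a framing of that point. Thus the points of $Y_g^{d,e}$ correspond bijectively to the polynomials $F\in\cP^{d,e}$ of geometric genus $g$. The pole orders of the elements of $\C[x,y]/F$ form the semigroup generated by $d$ and $e$, which has $(d-1)(e-1)/2$ gaps. Hence $\delta$ is the colength of this ring in its normalization.

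\begin{lemm}\label{lemm: Y}
If $d,e\geq2g$, then $Y_g^{d,e}\to\cM_g^1$ is an affine bundle. If $\delta<d+e$, then $Y_g^{d,e}$ is smooth of pure dimension $\dim\cP^{d,e}-\delta$.
\end{lemm}

\begin{proof}
The first assertion follows from Riemann--Roch. For the second, the deformations of $(C,p,x,y)$ with its framing are governed by the complex
\[T_C(-2p)\xrightarrow{(dx,dy)}\cO((d-1)p)\oplus\cO((e-1)p).\]
This map is injective. If $\mathcal N$ is its cokernel, the tangent space is $\H^0(C,\mathcal N)$ and the obstructions lie in $\H^1(C,\mathcal N)$. The map does not vanish at $p$. Let $R$ be its divisor of zeros. A branch of multiplicity $\mu$ of the plane curve contributes $\mu-1$ to $\deg R$ and at least $\mu-1$ to $\delta$, so $\deg R\leq\delta$. The quotient of $\mathcal N$ by its torsion is a line bundle of degree $2g-2+d+e-\deg R>2g-2$. Hence $\H^1(C,\mathcal N)=0$. The dimension is the Euler characteristic of $\mathcal N$, namely $g+d+e-1=\dim\cP^{d,e}-\delta$.
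\end{proof}

Now let $e'>e$ be prime to $d$, and put $m=e'-e$. Let $\Gamma$ be the smooth projective curve with equation
\[y^d=x^e(1+x^m).\]
It is a cyclic cover of $\P^1$, totally ramified over $m+2$ points, so its genus is $h=m(d-1)/2$. We denote by $0$ and $\infty$ its points over $x=0$ and $x=\infty$. We frame each of them by the unique vector for which both $x$ and $y$ have leading coefficient $1$. This makes $\Gamma$ a point of $\cM_h^2$.

\begin{prop}\label{prop: degeneration}
If $d,e\geq2g$ and $e'\geq2(d-1)e$, the operator $[\Gamma]:A_g\to A_{g+h}$ factors through $\M(Y_{g+h}^{d,e'})$.
\end{prop}

Note that $Y_{g+h}^{d,e'}$ and $Y_g^{d,e}$ have the same invariant $\delta$.

\begin{proof}
Put $Y=Y_g^{d,e}$. It is smooth and $\M(Y)\cong A_g$ by Lemma \ref{lemm: Y}. Let $C\to Y$ be the universal curve and let $F$ be its equation. The polynomial $\Theta(x)=x^{e'-2(d-1)e}\Delta_F(x)^2$ is monic of degree $e'$. Over $B=Y\times\A^1$, with coordinate $t$ on $\A^1$, consider
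\[F_t=F-t^{dm}\,\Theta.\]
In the coordinates $\xi=t^dx$ and $\eta=t^ey$, the polynomial $t^{de}F_t$ defines a morphism $B\to\cP^{d,e'}$, whose value along $t=0$ is $\eta^d-\xi^e-\xi^{e'}$.

Let $\mathcal T\subset\P^1_x\times\P^1_\xi\times B$ be the closure of the locus $\xi=t^dx$. It is normal, and its fibers along $t=0$ consist of two lines meeting at the point $(x,\xi)=(\infty,0)$. Let $\mathcal C$ be the normalization of $\mathcal T$ in the field extension of degree $d$ defined by $F_t$. We describe $\mathcal C$ along $t=0$, using the fact that normalization commutes with completion for varieties.

\emph{Where $x\neq\infty$.} We work over an affine open subset of $Y$. In the ring $S=\cO_Y[x,y]/F$, the discriminant is a multiple of the derivative $F_y$. So $\Theta=F_y^2\theta$ for some $\theta\in S$. By Taylor's formula,
\[F_t(x,y+F_yz)=F_y^2\,\bigl(z+z^2Q(z)-t^{dm}\theta\bigr)\]
for some $Q\in S[z]$. The last factor has a root $z\in tS[[t]]$. This root defines a map of algebras
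\[\cO_Y[x][[t]][y]/F_t\to S[[t]].\]
Both sides are free of rank $d$ over $\cO_Y[x][[t]]$ and the map is the identity modulo $t$, so it is an isomorphism. The normalization of $S$ is the ring of functions on $C-p$. Hence this part of $\mathcal C$ is formally the constant deformation of $C-p$.

\emph{At the nodes.} A complete local ring of $\mathcal T$ at a node is the ring of invariants of $\mu_d$ in $\widehat\cO_Y[[u,v]]$, where $x=u^{-d}$, $\xi=v^d$ and $t=uv$. If we put $y=u^{-e}z$, the equation $u^{de}F_t=0$ becomes
\[z^d-1+\sum a_{ij}u^{de-di-ej}z^j-v^{dm}\cdot u^{de'}\Theta(u^{-d})=0.\]
It has a unique root with $z\equiv1$ modulo $(u,v)$, and the $d$ conjugates of $y=u^{-e}z$ are distinct. So $\mathcal C$ has a single point above the node, with complete local ring $\widehat\cO_Y[[u,v]]$. On the branch $v=0$, the vector $\partial_u$ is the framing of $C$. On the branch $u=0$ we have $\xi=v^d$ and $\eta=v^e(1+v^{dm})^{1/d}$, so $\partial_v$ is the framing of $\Gamma$ at $0$.

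\emph{Where $\xi\neq0,\infty$.} The equation reduces modulo $t$ to that of $\Gamma$, which is smooth there.

\emph{Where $\xi=\infty$.} The same use of Hensel's lemma, with $\xi=w^{-d}$ and $\eta=w^{-e'}(1+\cdots)$, gives the complete local ring $\widehat\cO_B[[w]]$. This holds for all $t$. It provides a framed section of $\mathcal C$, which along $t=0$ is the framed point $\infty$ of $\Gamma$.

Since $\mathcal C$ is proper over $B$, there is an open neighbourhood $X$ of $Y\times0$ over which $\mathcal C$ satisfies the hypotheses of Lemma \ref{lemm: recognition}. Its restriction to $X_0=Y$ is $C$ with $\Gamma$ attached. Therefore $[\Gamma]$ is the composite
\[A_g\cong\M(Y)\xrightarrow{\spe_t}\M(X^*)\to A_{g+h}.\]
The functions $\xi$ and $\eta$ lift $X^*\to\cM_{g+h}^1$ to a morphism $X^*\to Y_{g+h}^{d,e'}$.
\end{proof}

The curve $\Gamma$ depends on $g$. To compare it with a fixed curve we need a commutation relation. Let $P\in\cM_0^3$ be the projective line with coordinate $w$, marked points $0,\infty,1$ and tangent vectors $\partial_w,\partial_{1/w},\partial_w$. Choose a point $E\in\cM_1^1$, and let $\pi\in\H_0(\cM_1^2)$ be obtained by gluing $E$ to the third point of $P$. This class has degree one.

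\begin{prop}\label{prop: commutation}
For all $d,e,e'$ as above, $\pi\Gamma=\Gamma\pi$ in $\H_0(\cM_{h+1}^2)$.
\end{prop}

\begin{proof}
Let $V=\A^1-\{x(1+x^m)=0\}$, and let $\Gamma'\subset\Gamma$ be its preimage, a $\mu_d$-torsor over $V$. Choose monomials $t_0$ and $t_\infty$ in $x^{\pm1}$ and $y^{\pm1}$ that are local parameters at $0$ and at $\infty$. They are compatible with the framings. Specialization on small neighbourhoods of $0$ and $\infty$ defines classes $b_0,b_\infty\in\H_0(\Gamma')$ of degree one.

We claim that $b_0=b_\infty$. The group $\mu_d$ multiplies $t_0$ and $t_\infty$ by roots of unity, so both classes are invariant by Proposition \ref{prop: sp}(2) and (5). By (M4), it is enough to compare their images in $\H_0(V)$. These are the specializations for the local parameters $t_0^d$ and $t_\infty^d$, which have the form $x(1+x^m)^a$ and $x^{-1}(1+x^{-m})^{a'}$. The degree and the units $x$ and $x-\rho$, for $\rho^m=-1$, give an isomorphism
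\[\M(V)\cong\Q(0)\oplus\Q(1)[1]^{\oplus(m+1)}.\]
By Proposition \ref{prop: sp}(1) and (6), the value of a unit on a specialization is its leading coefficient, viewed in $\C^\times\otimes\Q$. Here all the leading coefficients are roots of unity, which proves the claim.

Let $f:\Gamma'\to\cM_h^3$ send a point $z$ to the curve $\Gamma$ with its two framed points and the third point $z$, framed by the vector field $d\cdot x\partial_x$. To compute $f_*b_0$, let $U$ be a neighbourhood of $0$ and blow up $\Gamma\times U$ at $(0,0)$. The exceptional line has the coordinate $w=t_0/t_0(z)$, and the node has the equation $t_0\cdot w^{-1}=t_0(z)$. The third point specializes to $w=1$ with vector $\partial_w$. The first point specializes to $w=0$, and its vector tends to $\partial_w$ after multiplication by $t_0(z)$. This multiplication does not affect $f_*b_0$, by Proposition \ref{prop: sp}(6). By Lemma \ref{lemm: recognition}, $f_*b_0$ is obtained by gluing the second point of $P$ to the first point of $\Gamma$.

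The computation at $\infty$ is the same, with the coordinate $w=t_\infty(z)/t_\infty$ and the equation $t_\infty\cdot w=t_\infty(z)$. The third vector again tends to $\partial_w$, because $d\cdot x\partial_x$ is $-t_\infty\partial_{t_\infty}$ to first order. So $f_*b_\infty$ is obtained by gluing the second point of $\Gamma$ to the first point of $P$. Finally, glue $E$ to the third point on both sides of the equation $f_*b_0=f_*b_\infty$ and apply Lemma \ref{lemm: associativity}.
\end{proof}

\section{Proof of the main theorem}

We begin by showing that $\M(Y_g^{d,e})$ is Tate in a range when $d$ and $\delta$ are fixed and $e$ is large. We will stratify $\cP^{d,e}$ by the multiplicities of the roots of the discriminant.

Fix $d\geq2$. For $\nu\geq0$, let $J_\nu$ be the variety of monic polynomials of degree $d$ in $y$, with coefficients in $\C[x]/x^{2\nu+1}$, whose discriminant has order exactly $\nu$ in $x$. The next proof uses the root valuation strata of \cite{gkm}.

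\begin{lemm}\label{lemm: local}
The motive $\M^c(J_\nu)$ is mixed Tate.
\end{lemm}

\begin{proof}
Put $R=\C[[x]]$ and $R'=\C[[x^{1/d!}]]$. Let $\gamma$ generate the Galois group of $R'$ over $R$, and normalize the valuation by $\ord x=1$. For a permutation $w\in\Sigma_d$, put
\[R_w=\{\phi\in (R')^d:\gamma\phi_i=\phi_{w(i)}\text{ for all }i\}.\]
This is a free $R$-module of rank $d$. We identify $R_w/x^{\nu+1}$ with the space of those $\phi$ that involve only exponents smaller than $\nu+1$. Let $T_w$ be the subvariety of this vector space on which
\[\sum_{i\neq j}\ord(\phi_i-\phi_j)=\nu.\]
Each term of the sum is semicontinuous, hence locally constant on $T_w$. Fixing all the terms defines the complement of finitely many hyperplanes in a linear subspace. By (M1) and induction on the number of hyperplanes, $\M^c(T_w)$ is mixed Tate.

For $\phi\in T_w$, let $F_\phi=\prod_i(y-\phi_i)\in R[y]$. By Lagrange interpolation, the monic polynomials of degree $d$ in $R[y]$ whose coefficients are arbitrary can be written as
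\begin{equation}\label{eq: Lagrange}
F=F_\phi+\sum_iu_i\prod_{j\neq i}(y-\phi_j),\qquad u_i=F(\phi_i)/F_\phi'(\phi_i),
\end{equation}
with $u\in R_w[1/x]$. We say that $F$ is close to $\phi$ if $u\in x^{\nu+1}R_w$. Since $\ord F'_\phi(\phi_i)\leq\nu$, this condition depends only on $F$ modulo $x^{2\nu+1}$. Let $I_w$ be the variety of pairs $(\phi,F\bmod x^{2\nu+1})$ with $F$ close to $\phi$. The determinant of the map $u\mapsto F-F_\phi$ is $\prod_{i<j}(\phi_i-\phi_j)$ times a factor independent of $\phi$, so its order is constant. The fibers of $I_w\to T_w$ are therefore linear subspaces of constant dimension, translated by $F_\phi$. Thus $I_w$ is a vector bundle over $T_w$, and $\M^c(I_w)$ is mixed Tate.

We claim that $F$ is close to $\phi$ if and only if its roots can be numbered so as to be congruent to the $\phi_i$ modulo $x^{\nu+1}$. If they can, we see that $F$ is close to $\phi$ by factoring $F(\phi_i)$. Conversely, substitute $y=\phi_i+x^{\nu+1}z$ in \eqref{eq: Lagrange} and divide by $x^{\nu+1}F_\phi'(\phi_i)$. The differences $\phi_i-\phi_j$ have order less than $\nu+1$, so the result lies in $R'[z]$ and reduces to $z$ plus a constant. Hensel's lemma gives the required root.

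It follows that $I=\coprod_wI_w$ maps onto $J_\nu$, and that the geometric fibers of this map are the numberings of the roots. These are the orbits of $\Sigma_d$. By (M4), it remains to prove that $I\to J_\nu$ is proper, for which we use the valuative criterion. Let $F$ have coefficients in $\C[[s]][x]$, with discriminant equal to $x^\nu$ times a unit of $\C[[s,x]]$. By Abhyankar's lemma, its roots lie in $\C[[s,x^{1/d!}]]$. Each difference of two roots is a power of $x^{1/d!}$ times a unit, since this is true of their product. Hence every numbering of the roots defines a $\C[[s]]$-point of $I$, and every lift of $F$ over $\C((s))$ extends.
\end{proof}

For $F\in\cP^{d,e}$, let $\ex(F)$ be the degree of $\Delta_F$ minus the number of its distinct roots. This function is upper semicontinuous. In each coefficient of $F$ as a polynomial in $y$, the terms of degree less than $e/d$ in $x$ are arbitrary. So these coefficients can be prescribed freely along any effective divisor of degree at most $e/d$ on the line.

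\begin{lemm}\label{lemm: codimension}
For each $b\geq1$ there is an integer $n$, depending only on $b$ and $d$, such that the locus $\{\ex\geq n\}$ has codimension at least $b$ in $\cP^{d,e}$ whenever $e\geq5dn$.
\end{lemm}

\begin{proof}
Put $\nu=(d-1)(b+1)$ and $n=b\nu$. If $\ex(F)\geq n$, then $\Delta_F$ has at least $b$ multiple roots, or it has a root of multiplicity at least $\nu$.

The discriminant defines a reduced hypersurface in $\A^d$, so its tangent scheme has codimension at least $2$ in the space of $1$-jets of $\A^d$. Having $b$ given multiple roots therefore has codimension at least $2b$. Letting the roots vary, we get codimension at least $b$.

Up to a constant, the discriminant is monic of degree $d-1$ in the constant coefficient of a polynomial. If the other coefficients are fixed power series in $x$ and the discriminant has order at least $\nu$, there are therefore only finitely many possibilities for the constant coefficient modulo $x^{b+1}$. So having a given root of multiplicity at least $\nu$ has codimension at least $b+1$. Letting the root vary, we again get codimension at least $b$.
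\end{proof}

\begin{prop}\label{prop: Y is Tate}
Fix $d\geq2$, $\delta\geq0$ and $c\geq1$. For all sufficiently large $e$ prime to $d$, and for $g=(d-1)(e-1)/2-\delta$, the variety $Y_g^{d,e}$ is smooth and its motive is Tate below $c$.
\end{prop}

\begin{proof}
Write $Y=Y_g^{d,e}$ and $\cP=\cP^{d,e}$. Let $n$ be given by Lemma \ref{lemm: codimension} for $b=\delta+c$, and assume that $e\geq5dn$ and $d+e>\delta$. Then $Y$ is smooth by Lemma \ref{lemm: Y}, and the locus $\{\ex\geq n\}$ has dimension at most $\dim Y-c$.

Let $\mathbf S$ be the thick subcategory of motives $N$ such that $N^\vee(\dim Y)$ is Tate below $c$. It contains the mixed Tate motives. By (M1) and (M3), it also contains $\M^c(Z)$ whenever $\dim Z\leq\dim Y-c$. By (M3), we have to prove that $\M^c(Y)$ is in $\mathbf S$.

Let $\lambda=(\nu_1,\ldots,\nu_r)$ be a possibly empty sequence of integers $\nu_i\geq2$, with $|\lambda|=\sum(\nu_i-1)<n$. Let $W_\lambda$ be the variety of tuples $(F,x_1,\ldots,x_r)$, where $F\in\cP$ and the $x_i$ are distinct roots of $\Delta_F$ of multiplicity exactly $\nu_i$. We have $\sum(2\nu_i+1)\leq5|\lambda|\leq e/d$. Taking jets at the $x_i$ therefore makes $W_\lambda$ an affine bundle over
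\[\{(x_1,\ldots,x_r)\in\A^r:x_i\neq x_j\text{ for }i\neq j\}\times\prod_iJ_{\nu_i}.\]
By Lemma \ref{lemm: local}, $\M^c(W_\lambda)$ is mixed Tate.

Let $W_\lambda^\circ\subset W_\lambda$ be the open subset on which the other roots of $\Delta_F$ are simple. We show by descending induction on $|\lambda|$ that $\M^c(W_\lambda^\circ)$ is in $\mathbf S$. The map $W_\lambda\to\cP$ has finite fibers, so the closed subset of $W_\lambda$ on which $\ex\geq n$ has dimension at most $\dim Y-c$. We stratify the rest of $W_\lambda-W_\lambda^\circ$ by the list $\mu$ of the multiplicities of the other multiple roots. Numbering these roots gives a finite map from $W^\circ_{(\lambda,\mu)}$ onto the corresponding stratum, whose fibers are the orbits of a product of symmetric groups. Since $|\lambda|<|(\lambda,\mu)|<n$, the inductive step follows from (M1) and (M4).

Let $\cP_\lambda\subset\cP$ be the image of $W_\lambda^\circ$. These subvarieties stratify $\{\ex<n\}$, and $\M^c(\cP_\lambda)$ is in $\mathbf S$ by (M4). Let $Y_\lambda$ be the preimage of $\cP_\lambda$ under the injective morphism $Y\to\cP$. The complement of the $Y_\lambda$ in $Y$ has dimension at most $\dim Y-c$. So it is enough to show that $Y_\lambda$ maps by a finite bijection onto an open and closed subset of $\cP_\lambda$, for then $\M^c(Y_\lambda)$ is a summand of $\M^c(\cP_\lambda)$.

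Choose a proper surjection $B\to\cP_\lambda$ with $B$ smooth. The multiplicities of the roots of $\Delta_F$ are constant over $B$. The reduced zero locus of $\Delta_F$, together with the section at infinity, is therefore a divisor in $\P^1\times B$ that is finite \'etale over $B$. The cover defined by $F$ is \'etale away from this divisor. By Abhyankar's lemma \cite[Expos\'e XIII, \S5]{sga1}, its normalization is a smooth proper family over $B$, whose fibers are the normalizations of the curves $F=0$. In particular the genus is locally constant on $B$. On the union $B_g$ of the components where it equals $g$, the point at infinity and the functions $x,y$ define a surjective morphism $B_g\to Y_\lambda$. Since $B_g$ is proper over $\cP_\lambda$, so is $Y_\lambda$. Its image is closed, and so is the complement of its image, which is the image of $B-B_g$.
\end{proof}

\begin{prop}\label{prop: sigma is Tate}
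For all $c\geq1$ and $g\geq1$, some iterate $\sigma^k:A_g\to A_{g+k}$ is $c$-Tate.
\end{prop}

\begin{proof}
We first prove this for $[\pi]$ in place of $\sigma$. Choose coprime integers $d,e\geq2g$, and then a very large $e'$ prime to $d$. By Propositions \ref{prop: degeneration} and \ref{prop: Y is Tate}, the operator $[\Gamma]:A_g\to A_{g+h}$ is $c$-Tate. The class $\Gamma-\pi^h\in\H_0(\cM_h^2)$ has degree zero, so Corollary \ref{coro: nilpotent operators} gives
\[([\Gamma]-[\pi]^h)^n=0\]
for some $n$. The operators $[\Gamma]$ and $[\pi]$ commute by Proposition \ref{prop: commutation}. Expanding this relation shows that $[\pi]^{hn}:A_g\to A_{g+hn}$ factors through $[\Gamma]:A_g\to A_{g+h}$, so it is $c$-Tate. Thus for each $g$ there is an integer $l(g)$ such that $[\pi]^{l(g)}$ is $c$-Tate on $A_g$.

Now write $\varepsilon=\pi+\beta$, where $\beta$ has degree zero. By Corollary \ref{coro: nilpotent operators}, there is an integer $n$, independent of $k$, such that $\sigma^k$ is a sum of words
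\[[\pi]^{k_s}[\beta]\cdots[\beta][\pi]^{k_1}[\beta][\pi]^{k_0}\]
with $s<n$. Such a word is $c$-Tate on $A_g$ unless
\[k_j<l(g+k_0+\cdots+k_{j-1}+j)\qquad\text{for all }j\leq s.\]
These inequalities successively bound $k_0,\ldots,k_s$, and hence $k$, in terms of $g$, $n$ and the function $l$. So for $k$ large every word is $c$-Tate on $A_g$.
\end{proof}

We can now prove the motivic form of our main result.

\begin{theo}\label{theo: main}
For all $c\geq1$ and $g\geq1$, there are an integer $k$ and a morphism $\psi:K_c\to\M(\cM_{g+k}^1)$ in $\DM_{<c}$ such that $\psi\kappa=\sigma^k$ and $\kappa\psi=\id$. In other words, $\kappa$ is an isomorphism in the category of ind-objects of $\DM_{<c}$ from the sequence
\[\M(\cM_1^1)\xrightarrow{\sigma}\M(\cM_2^1)\xrightarrow{\sigma}\cdots\]
to the pure Tate motive $K_c$.
\end{theo}

\begin{proof}
We apply Proposition \ref{prop: criterion}. Its second hypothesis is Proposition \ref{prop: sigma is Tate}. The $i$-th cohomology group of a smooth variety has weights at least $i$, so $\H_{<c}(A_g)$ is concentrated in degrees less than $2c$. For $g$ large, the theorems of Harer and of Madsen and Weiss say that the monomials in the $\kappa_i$ form a basis of the cohomology in these degrees. A monomial of degree $q$ has weight $2q$. Hence $\H_{<c}(K_c)\to\H_{<c}(A_g)$ is an isomorphism, which is the first hypothesis.
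\end{proof}

In the next statement, $\kappa_i$ has bidegree $(2i,i)$.

\begin{coro}\label{coro: main}
The map
\[\H^*(\on{Spec}\C,\Q(*))[\kappa_1,\kappa_2,\ldots]\to\varprojlim_g\H^*(\cM_g^1,\Q(*))\]
is an isomorphism in each bidegree. In particular, the monomials of degree $i$ in the $\kappa$ classes form a basis of $\varprojlim_g\CH^i(\cM_g^1)$. For each $g$ there is an integer $k$ such that the image of $\CH^*(\cM_{g+k}^1)\to\CH^*(\cM_g^1)$ is the subring generated by the $\kappa$ classes.
\end{coro}

\begin{proof}
Fix a bidegree $(p,q)$ and take $c>q$. The functor $\DM(-,\Q(q)[p])$ factors through $\DM_{<c}$, and its value on $K_c$ is the part of bidegree $(p,q)$ of the polynomial ring. Apply this functor to Theorem \ref{theo: main}. The equation $\kappa\psi=\id$ shows that $\kappa^*$ is injective for large genus. The equation $\psi\kappa=\sigma^k$ shows that $(\sigma^k)^*$ and $\kappa^*$ have the same image in genus $g$. This proves the first two assertions. For the last one, take $c>\dim\cM_g^1$.
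\end{proof}

We end with a version that does not involve specialization. Let $\iota_k:\bM_{g,1}\to\bM_{g+k,1}$ be the morphism that attaches a chain of $k$ copies of $\varepsilon$, and let $\psi_1\in\CH^1(\cM_{g,1})$ be the class of the cotangent line.

\begin{coro}\label{coro: compact}
Fix $g\geq1$. For $k$ large, the following statements hold.
\begin{enumerate}
\item For every $\alpha\in\CH^*(\bM_{g+k,1})$, the restriction of $\iota_k^*\alpha$ to $\cM_{g,1}$ is congruent modulo $\psi_1$ to a polynomial in the $\kappa$ classes.
\item All the points $\iota_k(C)$, for $C\in\cM_{g,1}$, have the same class in $\CH_0(\bM_{g+k,1})$.
\end{enumerate}
\end{coro}

\begin{proof}
Since our coefficients are rational, we may replace $\bM_{g,1}$ by its coarse space. This is the quotient of a smooth projective variety by a finite group \cite{boggipikaart}. By Proposition \ref{prop: sp}(1), the maps $A_g\to\M(\bM_{g,1})$ intertwine $\sigma^k$ and $\iota_k$. So (1) follows from Corollary \ref{coro: main} and the identity $\CH^*(\cM_g^1)=\CH^*(\cM_{g,1})/(\psi_1)$.

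For (2) we take $c=1$. Then $K_1=\Q(0)$ and $\kappa$ is the degree. By Theorem \ref{theo: main}, for $k$ large, $\sigma^k$ sends the difference of any two points of $\cM_g^1$ to a morphism that is zero in $\DM_{<1}$, so that factors through an object of $\DM^{\geq1}$. For $W$ smooth and projective, Kahn and Sujatha \cite{kahnsujatha} show that $\CH_0(W)$ is the group of maps from $\Q(0)$ to $\M(W)$ in the quotient of the category of effective motives by $\DM^{\geq1}$. The same then holds for quotients of $W$ by finite groups, by (M4). Hence the difference of the two points vanishes in $\CH_0(\bM_{g+k,1})$.
\end{proof}

\end{document}
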